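# The asymptotic error distributions of all SDE solvers, and the uncomputability of the best one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which asymptotic error distributions can occur when a smooth system of stochastic differential equations is approximated by an arbitrary method using $N$ adaptively chosen Wiener integrals. They are exactly the randomly shifted Gaussian mixtures whose covariance lies in a random convex set, which is determined by the first non-vanishing Lie brackets of the coefficients. It follows that the minimal root-mean-square error has an exact asymptotic constant. We compute this constant for scalar outputs and for two non-commuting noises, and we find it in general up to a factor independent of all dimensions. We then prove that no algorithm computes the constant for general systems, even for rational linear combinations of Lévy areas. The proof turns the optimal choice of Wiener integrals into a packing problem for projections and uses $\mathrm{MIP}^*=\mathrm{RE}$.

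## 1 Introduction

Let $W$ be an $m$-dimensional standard Brownian motion, and let $X$ solve the stochastic differential equation (SDE)

$$
dX_t=f(X_t)\,dt+\sum_{i=1}^m g_i(X_t)\circ dW^i_t,\qquad X_0=x_0\in\mathbb R^d. \tag{1.1}
$$

The task is to approximate $F=\varphi(X_T)$, where $\varphi:\mathbb R^d\to\mathbb R^q$.

A *measurement* is a Wiener integral $\xi(u)=\int_0^T u\cdot dW$ with $u\in\mathfrak h:=L^2([0,T];\mathbb R^m)$. An *$N$-measurement method* has a random seed independent of $W$ and makes $N$ measurements. Each integrand may depend measurably on the seed and on the earlier results. The output $\widehat F_N$ is any measurable function of the seed and all results.

This class contains every explicit, implicit or multistep scheme built from $N$ increments, time integrals, or Fourier or polynomial coefficients of the components of $W$. The step control may be adaptive and anticipating. Only measurements are counted, and arithmetic is free. We ask which error laws these methods can have, and how small the error can be.

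### 1.1 Research background

Limit theorems for normalized errors go back to Kurtz and Protter [18] and Jacod and Protter [13], who treated the Euler scheme. Jin [15] reached diffusion-implicit schemes by comparing them with explicit "appurtenant" ones. He obtained the limit laws of the midpoint rule and of stochastic Runge–Kutta methods, and used them to look for the method with the smallest error. Fukasawa, Hirokane and Kardaras [9] found the limit law of local linearization. Fukasawa and Obłój [10] optimized the Euler limit over random partitions. Each of these results concerns a prescribed family of schemes.

Optimality among all methods has been studied for restricted information. Clark and Cameron [5], Newton [22], and Castell and Gaines [4] considered equidistant increments. Müller-Gronbach [21] found exact constants for scalar equations and adaptive point evaluations. Dickinson [7] solved the problem for one second iterated integral and non-adaptive Wiener integrals; see also [8]. To our knowledge, the set of possible limit laws and the optimal constant for systems have not been determined before.

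### 1.2 A quadratic appurtenant framework

The comparison idea of [15] needs a one-step equation, which a general method does not have. We therefore attach an appurtenant object to the solution instead of the scheme.

| Step | Content |
|---|---|
| **1** | Spend $o(N)$ measurements on a coarse grid. Up to a negligible error, the unknown part of $F$ becomes a tuple of Gaussian quadratic forms. |
| **2** | Further measurements compress these forms to a subspace of finite codimension. Determine the limiting set of covariances of the compressions. |
| **3** | Show that $q$ last measurements make the unknown part asymptotically Gaussian, whatever was measured before. |

We work under two assumptions. Write $[u,v]=\nabla v\,u-\nabla u\,v$ and $\operatorname{ad}_f=[f,\cdot]$.

**Assumption 1.** The maps $f,g_i,\varphi$ are smooth, and all their derivatives grow at most polynomially. The first derivatives of $g_i$ and of $f+\frac12\sum_i\nabla g_i\,g_i$ are bounded.

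**Assumption 2.** The integer $\mu\ge1$ satisfies $[g_i,\operatorname{ad}_f^a g_j]\equiv0$ for all $i,j$ and all $0\le a\le\mu-2$.

Assumption 2 always holds with $\mu=1$. For commuting noise, including scalar noise, it holds with $\mu=2$. The results are informative for the largest admissible $\mu$. With $J_t$ the Jacobian of the flow, put

$$
\nu=\mu-\tfrac12,\qquad B_{ij}=[g_i,\operatorname{ad}_f^{\mu-1}g_j],\qquad
\beta_{ij}(t)=\nabla\varphi(X_T)J_TJ_t^{-1}B_{ij}(X_t)\in\mathbb R^q. \tag{1.2}
$$

We view $\beta(t)$ as a $q$-tuple of $m\times m$ matrices $\beta^k(t)$.

### 1.3 Main results and contributions

Proposition 3.4 associates with $\beta$ a closed convex set $\mathcal K(\beta)$ of covariance matrices. Let $\mathfrak c(\beta)$ be the smallest trace in this set. Our results are as follows.

- **Classification** (Theorem 4.2). The stable limits of $N^\nu(F-\widehat F_N)$, over all sequences of methods, are exactly the variables $Z+\Sigma^{1/2}G$. Here $\Sigma\in\mathcal K(\beta)$, the shift $Z$ is arbitrary, and $G$ is an independent standard normal vector. The minimal root-mean-square error $e_N$ satisfies $N^{2\nu}e_N^2\to\mathbf E\,\mathfrak c(\beta)$ (Theorem 4.3).

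- **Formulas** (Theorems 5.1 and 5.2). The constant is explicit if $q=1$, or if $m=2$ and $\mu=1$. In general it is equivalent to an averaged Schatten norm of $\beta$, up to a factor depending only on $\mu$. For $\mu=1$ this determines $e_N$ asymptotically within a factor $\sqrt6$, for all $d,m,q$.

- **Uncomputability** (Theorem 6.4). No algorithm computes $\lim_N Ne_N^2$ from the coefficients of the system, even if these are affine with rational entries. The search for sharp constants therefore has no effective solution for general systems.

Section 2 collects Gaussian preliminaries. Section 3 carries out Steps 1 and 2, and Section 4 proves the classification. Sections 5 and 6 contain the two applications, and Section 7 concludes.

## 2 Preliminaries

For operators, $\|\cdot\|$ is the Hilbert–Schmidt norm and $\|\cdot\|_{\rm op}$ is the operator norm. Projections are orthogonal, and $\operatorname{codim}P=\dim\ker P$. The letter $C$ denotes a varying constant. Stable convergence is relative to $\sigma(W)$. Thus $E_N\to E$ stably means that $(W,E_N)\to(W,E)$ in law.

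### 2.1 Conditioning on adaptive measurements

Fix an orthonormal basis of $\mathfrak h$, and let $\Pi_k$ project onto its first $k$ vectors. For $u\in\mathfrak h$ and a self-adjoint Hilbert–Schmidt operator $H$, set

$$
\xi(u)=\lim_k\xi(\Pi_ku),\qquad Q(H)=\lim_k\big(\langle\Pi_k\xi,H\Pi_k\xi\rangle-\operatorname{tr}\Pi_kH\big).
$$

These are jointly measurable versions of the single and double Wiener integrals. The limits still exist almost surely when $\xi$ is changed by a random element of $\mathfrak h$. This justifies their use with the data-dependent $u$ and $H$ below. The next fact is standard; see [24].

**Lemma 2.1.** *Let $\mathcal I$ be generated by the seed and finitely many adaptive measurements. Let $P$ project onto the orthogonal complement of their integrands. Given $\mathcal I$, the noise $\xi$ has the law of $\eta+P\xi'$, where $\eta\in\ker P$ is $\mathcal I$-measurable and $\xi'$ is an independent white noise.*

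*Proof.* Use induction. Given the past, the next integrand $u$ is fixed. Measuring it reveals $\xi'(Pu)$, which is independent of the components of $\xi'$ orthogonal to $Pu$. ∎

### 2.2 Gaussian quadratic forms

For a tuple $H=(H_1,\dots,H_q)$, the vector $Q(H)$ has covariance

$$\Gamma(H)=(2\operatorname{tr}H_kH_l)_{k,l}.$$

Since $u^\top\Gamma(H)u=2\|u\cdot H\|^2$, compression can only decrease $\Gamma$ in the order of symmetric matrices.

**Lemma 2.2.** *In the setting of Lemma 2.1, let $H$ be an $\mathcal I$-measurable tuple and put $\delta=\max_k\|H_k\|_{\rm op}$. There are $q$ further measurements, leading to $\mathcal I'$ and $P'\le P$, such that*

$$Q(H)=A+Q(P'HP')+R.$$

*Here $A$ is $\mathcal I'$-measurable and $\mathbf E[|R|^2\mid\mathcal I]\le4q^2\delta^2$. Given $\mathcal I'$, the middle term is centered with covariance $\Gamma(P'HP')$, and*

$$
\Big|\mathbf E\big[e^{\mathrm iu\cdot Q(P'HP')}\mid\mathcal I'\big]-e^{-u^\top\Gamma(P'HP')u/2}\Big|\le C_q|u|\delta. \tag{2.1}
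$$

*Proof.* By Lemma 2.1, $Q(H_k)$ is the sum of a known term, $2\xi(PH_k\eta)$ and $Q(PH_kP)$. Measure the $q$ linear terms. Let $(e_i)$ be an orthonormal basis of the range of $P-P'$, and put $\eta'=\sum_i\xi(e_i)e_i$. Expanding again, $Q(PH_kP)$ is the sum of a known term, $R_k=2\xi(P'H_k\eta')$ and $Q(P'H_kP')$. The bound on $R$ follows from $\mathbf E[|\eta'|^2\mid\mathcal I]\le q$.

Let $\lambda_j$ be the eigenvalues of $P'(u\cdot H)P'$. Put $s=\sum\lambda_j^2$ and $\epsilon=\max|\lambda_j|$. The conditional characteristic function is $\prod_j e^{-\mathrm i\lambda_j}(1-2\mathrm i\lambda_j)^{-1/2}$. For small $\epsilon$ it equals $e^{-s+O(\epsilon s)}$, which differs from $e^{-s}$ by at most $C\epsilon se^{-s/2}\le C\epsilon$. For $\epsilon$ bounded below, (2.1) is trivial. ∎

## 3 The quadratic appurtenant model

Divide $[0,T]$ into $n$ cells of length $h=T/n$, with left endpoints $t_c=ch$. The *coarse measurements* are the integrals of $(t-t_c)^a$ against $dW^i$ on each cell, for $0\le a\le\mu$. There are $m(\mu+1)n$ of them, and they generate a $\sigma$-field $\mathcal G_n$.

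On a cell, let $\mathsf V_h$ be periodic integration. It annihilates constants. On the Fourier plane of frequency $j\ge1$ it acts as $\frac{h}{2\pi j}\mathsf R$, where $\mathsf R$ is the rotation by $\pi/2$. Let $q_c^{ij}$ be the double Wiener integral of the kernel $\mathsf V_h^\mu(t,s)$ against $dW^i_s\,dW^j_t$ on cell $c$. Its $L^p$ norms are $O(h^\mu)$.

Let $\mathbb B$ be the space of $q$-tuples of real $m\times m$ matrices satisfying $b^\top=(-1)^\mu b$. A *step function* is a $\mathbb B$-valued function that is constant on the cells of a uniform grid. The grid is part of the datum. For a step function $b$ with values $b_c$, define

$$
H[b]=\bigoplus_{c}\bigoplus_{j\ge1}\Big(\frac hj\Big)^{\mu}\mathsf m(b_c),\qquad \mathsf m(b)=\tfrac12(2\pi)^{-\mu}\,b^\top\otimes\mathsf R^\mu . \tag{3.1}
$$

Then $Q(H[b])=\frac12\sum_{c,i,j}(b_c)_{ij}\,q_c^{ij}$.

### 3.1 Reduction of the solution

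Write $\Phi_{s,t}$ for the flow. We use the usual moment bounds for $\Phi$, its first two derivatives and $J^{-1}$; see [17].

**Lemma 3.1.** *We have $B_{ji}=(-1)^\mu B_{ij}$. Moreover,*

$$
\Phi_{t_c,t_{c+1}}(x)=\Psi_c(x)+\tfrac12\sum_{i,j}B_{ij}(x)\,q_c^{ij}+R_c(x).
$$

*Here $\Psi_c(x)$ depends on $W$ only through the coarse measurements on cell $c$, and $\|R_c(x)\|_{L^p}\le C(1+|x|)^Ch^{\mu+1/2}$ for every $p<\infty$.*

*Proof.* Take $c=0$. Regard vector fields as differential operators, and compute modulo $\epsilon^{2\mu+1}$ for a formal parameter $\epsilon$. Let

$$dS_t=S_t\Big(\epsilon^2f\,dt+\epsilon\sum_i g_i\circ dW^i_t\Big),\qquad S_0=1.$$

Apply the truncated series $S_h$ to the identity map and put $\epsilon=1$. This gives the Stratonovich–Taylor expansion of $\Phi_{0,h}$, whose remainder has the asserted size [16, Chapter 5].

The process $U_t=S_te^{-t\epsilon^2f}$ solves $dU=U\circ dL$, where

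$$L_t=\sum_i\int_0^tG_i(s)\,dW^i_s,\qquad G_i(s)=\epsilon\, e^{s\epsilon^2\operatorname{ad}_f}g_i.$$

By Assumption 2,

$$
[G_i(s),G_j(t)]=\epsilon^2e^{s\epsilon^2\operatorname{ad}_f}\big[g_i,e^{(t-s)\epsilon^2\operatorname{ad}_f}g_j\big]
=\epsilon^{2\mu}\frac{(t-s)^{\mu-1}}{(\mu-1)!}B_{ij}.
$$

Antisymmetry of the bracket gives the symmetry of $B$. Any further factor $\epsilon$ annihilates this commutator. Hence $de^L=e^L\circ dL-\frac12[L,\circ\, dL]$, and so

$$
S_h=e^{L_h}e^{h\epsilon^2f}+\frac{\epsilon^{2\mu}}2\sum_{i,j}B_{ij}\iint_{0<s<t<h}\frac{(t-s)^{\mu-1}}{(\mu-1)!}\,dW^i_s\,dW^j_t .
$$

There is no Itô correction, because $B_{ii}=0$ when $\mu=1$. The first term depends only on the coarse measurements.

The kernel of $\mathsf V_h^\mu$ is $-h^{\mu-1}\mathsf B_\mu(\{(t-s)/h\})/\mu!$, where $\mathsf B_\mu$ is the Bernoulli polynomial and braces denote the fractional part. Since $\mathsf B_\mu(x+1)-\mathsf B_\mu(x)=\mu x^{\mu-1}$, this kernel differs from $\mathbf 1_{s<t}(t-s)^{\mu-1}/(\mu-1)!$ by a polynomial of degree $\mu$ in $t-s$. The double integral of that polynomial is a function of the coarse measurements. ∎

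Let $\beta_n$ be the step function with values $\mathbf E[\beta(t_c)\mid\mathcal G_n]$. The operators $\mathbf E[\cdot\mid\mathcal G_n]$ converge strongly to the identity on $L^4(\sigma(W))$, because the polygonal interpolations of $W$ converge uniformly. Also, $t\mapsto\beta(t)$ is continuous in $L^4$. Therefore

$$
\sup_t\|\beta_n(t)-\beta(t)\|_{L^4}\to0. \tag{3.2}
$$

**Proposition 3.2.** *We have $F=F_n+Q(H[\beta_n])+R_n$, where $F_n$ is $\mathcal G_n$-measurable and $n^\nu\|R_n\|_{L^2}\to0$.*

*Proof.* We use resampling, as in the Efron–Stein inequality. On cell $c$, replace the component of the noise orthogonal to the coarse integrands by an independent copy. Denote the resulting objects by $\widetilde X$, $\widetilde F$ and $\widetilde q_c$. By Lemma 3.1, in every $L^p$,

$$
X_{t_{c+1}}-\widetilde X_{t_{c+1}}=\tfrac12\sum_{i,j}B_{ij}(X_{t_c})(q_c^{ij}-\widetilde q_c^{ij})+O(h^{\mu+1/2}).
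$$

The map $\varphi\circ\Phi_{t_{c+1},T}$ is independent of both states on the left. Its derivative at $X_{t_{c+1}}$ is $\nabla\varphi(X_T)J_TJ_{t_{c+1}}^{-1}$. Taylor's formula, Hölder's inequality and (3.2) give, in $L^2$ and uniformly in $c$,

$$
F-\widetilde F=\tfrac12\sum_{i,j}\beta_{n,ij}(t_c)(q_c^{ij}-\widetilde q_c^{ij})+o(h^\mu).
$$

Put $\mathcal H_c=\mathcal G_n\vee\sigma(W_t:t\le t_c)$. Conditioning on $\mathcal H_{c+1}$ yields

$$
\mathbf E[F\mid\mathcal H_{c+1}]-\mathbf E[F\mid\mathcal H_c]
=\tfrac12\sum_{i,j}\beta_{n,ij}(t_c)\big(q_c^{ij}-\mathbf E[q_c^{ij}\mid\mathcal G_n]\big)+\rho_c .
$$

The left side and the main term are martingale differences, so the $\rho_c$ are orthogonal. Each has norm $o(h^\mu)$, and their sum has norm $o(h^{\nu})$. Summing over $c$ proves the claim. ∎

### 3.2 The attainable covariances

For a tuple $H$, let $\mathcal K_N(H)$ be the closure of

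$$
\{\Sigma:\ \Sigma\ge N^{2\nu}\Gamma(PHP)\text{ for some projection $P$ with }\operatorname{codim}P\le N\}.
$$

Let $\mathfrak c_N(H)$ be the smallest trace in $\mathcal K_N(H)$.

Deleting the frequencies $j\le j_0$ in (3.1) costs $2mnj_0$ dimensions. It leaves a tuple of squared Hilbert–Schmidt norm at most

$$
C(nj_0)^{-2\nu}\|b\|_{L^2}^2. \tag{3.3}
$$

In particular, $\mathfrak c_N(H[b])\le C\|b\|^2_{L^2}$ whenever $n\le N/(4m)$.

Define $d_N(H,H')$ as the infimum of all $\epsilon>0$ with the following property. There are closed subspaces $E,E'$ of codimension at most $\epsilon N$ and a surjective isometry $U:E\to E'$ such that the compressions satisfy

$$\sum_k\big\|H_k|_E-U^{-1}H'_k|_{E'}U\big\|^2\le\epsilon^2N^{-2\nu}.$$

Intersecting subspaces shows that $d_N$ satisfies the triangle inequality.

Suppose that $d_N(H,H')<\epsilon$. Given $P$, let $P'$ project onto $U(E\cap\operatorname{ran}P)$. Then

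$$
\operatorname{codim}P'\le\operatorname{codim}P+\epsilon N,\qquad
\|P'(u\cdot H')P'\|\le\|P(u\cdot H)P\|+\epsilon N^{-\nu}|u|. \tag{3.4}
$$

In the rest of this section $\beta\in L^2([0,T];\mathbb B)$ is deterministic. A sequence $(N_l,b_l)$ is *admissible for $\beta$* if $N_l\to\infty$, the step function $b_l$ has $o(N_l)$ cells, and $b_l\to\beta$ in $L^2$.

**Lemma 3.3.** *If $(N_l,b_l)$ and $(N_l,b_l')$ are admissible for $\beta$, then $d_{N_l}(H[b_l],H[b_l'])\to0$.*

*Proof.* Fix $\epsilon>0$. Choose a map $\psi:\mathbb B\to\mathbb B$ with finite range such that:

- $\psi$ is continuous at $\beta(t)$ for almost every $t$;
- $\psi\circ\beta$ takes each value of $\psi$ on a set of positive measure;
- $\|\psi\circ\beta-\beta\|_{L^2}$ is sufficiently small in terms of $\epsilon$.

Then $\psi\circ b_l\to\psi\circ\beta$ in $L^2$. Applying (3.3) to $b_l-\psi\circ b_l$ gives $d_{N_l}(H[b_l],H[\psi\circ b_l])\le\epsilon$ for large $l$. The same holds for $b'_l$.

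Let $v$ be a value of $\psi$. Suppose that $\psi\circ b_l$ takes it on $s_l=o(N_l)$ cells of length $h_l$. Then $s_lh_l$ converges to the measure $L_v>0$ of $\{\psi\circ\beta=v\}$. These cells contribute

$$\bigoplus_{k\ge1}\big(h_l/\lceil k/s_l\rceil\big)^\mu\,\mathsf m(v).$$

For any fixed $\epsilon'>0$, the coefficient equals $(L_v/k)^\mu(1+o(1))$ uniformly in $k>\epsilon'N_l$. The same is true for $\psi\circ b_l'$. Delete the summands with $k\le\epsilon'N_l$ and match the others. The squared difference is $o(1)\sum_{k>\epsilon'N_l}k^{-2\mu}=o(N_l^{-2\nu})$. Hence $d_{N_l}(H[\psi\circ b_l],H[\psi\circ b_l'])\to0$, and the triangle inequality finishes the proof. ∎

Define $\mathcal K(\beta)$ as the set of all limits of matrices $\Sigma_l\in\mathcal K_{N_l}(H[b_l])$ along all sequences admissible for $\beta$. Put

$$\mathfrak c(\beta)=\min\{\operatorname{tr}\Sigma:\Sigma\in\mathcal K(\beta)\}.$$

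**Proposition 3.4.** *The set $\mathcal K(\beta)$ is nonempty, closed and convex. Along every admissible sequence,*

$$
\operatorname{dist}\big(\Sigma,\mathcal K_{N_l}(H[b_l])\big)\to0\quad\text{for all }\Sigma\in\mathcal K(\beta), \tag{3.5}
$$

*and $\mathfrak c_{N_l}(H[b_l])\to\mathfrak c(\beta)$. The map $\beta\mapsto\mathcal K(\beta)$ has a closed graph, and $\mathfrak c$ is continuous on $L^2$.*

*Proof.* Nonemptiness follows from (3.3). Closedness of the graph follows by a diagonal argument.

Let $\Sigma\in\mathcal K(\beta)$. There are an admissible sequence $(N'_i,b'_i)$ and projections $P_i$ of codimension at most $N'_i$ with

$$(N_i')^{2\nu}\Gamma(P_iH[b'_i]P_i)\le\Sigma+o(1).$$

Fix $\theta\in(0,1)$. Let $i=i(l)\to\infty$ so slowly that $N'_i=o(N_l)$, and put $r=\lfloor\theta N_l/N_i'\rfloor$.

Split each cell of $b_i'$ into $r$ equal cells. The new step function has $o(N_l)$ cells. By (3.1), its tuple is equivalent to $r^{-\mu}H[b_i']^{\oplus r}$. The projection $P_i^{\oplus r}$ has codimension at most $\theta N_l$ and gives the covariance

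$$r^{-2\nu}\Gamma(P_iH[b'_i]P_i)\le N_l^{-2\nu}\big(\theta^{-2\nu}\Sigma+o(1)\big).$$

Lemma 3.3 and (3.4) transfer this bound to $H[b_l]$, with codimension at most $N_l$. Letting $\theta\uparrow1$ proves (3.5).

By (3.5), two elements of $\mathcal K(\beta)$ can be reached along the same sequence. In the construction above, take $\theta=1$. Use the projection for one element on a fixed fraction of the $r$ copies, and the projection for the other on the rest. This proves convexity.

Convergence of $\mathfrak c_{N_l}$ follows from (3.5) and the definition of $\mathcal K(\beta)$. Since it holds along every admissible sequence, another diagonal argument gives continuity of $\mathfrak c$. ∎

For a linear map $L$ of the outputs, the definition gives

$$
L\,\mathcal K(\beta)L^\top\subset\mathcal K(L\beta),\quad\text{with equality if $L$ is invertible.} \tag{3.6}
$$

## 4 Asymptotic error distributions of all methods

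From now on $\beta$ is again the random function (1.2). By Proposition 3.2 we can choose $n=n(N)\to\infty$, with $N/n\to\infty$ so slowly that

$$N^\nu\|R_n\|_{L^2}\to0,\qquad N^\nu n^{1/4-\mu}\to0.$$

**Lemma 4.1.** *For each $N$, make the coarse measurements, then any finite number of adaptive measurements, and finally the $q$ measurements of Lemma 2.2 for $H[\beta_n]$. Let $\mathcal I_N$ and $P_N$ be the resulting $\sigma$-field and projection. Then*

$$N^\nu(F-A_N)=G_N+o_{L^2}(1),$$

*where $A_N$ is $\mathcal I_N$-measurable. Given $\mathcal I_N$, the vector $G_N$ is centered with covariance $\Sigma_N=N^{2\nu}\Gamma(P_NH[\beta_n]P_N)$, and*

$$
\mathbf E\Big|\mathbf E[e^{\mathrm iu\cdot G_N}\mid\mathcal I_N]-e^{-u^\top\Sigma_Nu/2}\Big|\to0. \tag{4.1}
$$

*Proof.* The operator norms of $H[\beta_n]$ are at most $Ch^\mu\max_c|\beta_n(t_c)|$. This is $O(n^{1/4-\mu})$ in $L^4$. Apply Proposition 3.2 and Lemma 2.2. ∎

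**Theorem 4.2.** *Let Assumptions 1 and 2 hold, and let $E$ be an $\mathbb R^q$-valued random variable on an extension of the Wiener space. The following are equivalent.*

1. *There are $N$-measurement methods such that $N^\nu(F-\widehat F_N)\to E$ stably along some sequence $N\to\infty$.*
2. *There are such methods with convergence along all integers.*
3. *$(W,E)$ has the law of $(W,Z+\Sigma^{1/2}G)$, where $\Sigma\in\mathcal K(\beta)$ almost surely and $G$ is standard normal and independent of $(W,Z,\Sigma)$.*

*Proof.* **(1)⇒(3).** Insert the given method into Lemma 4.1. The total number of measurements is $N'=N+o(N)$, and

$$
(N'/N)^{2\nu}\Sigma_N\in\mathcal K_{N'}(H[\beta_n]). \tag{4.2}
$$

The variable $Z_N=N^\nu(A_N-\widehat F_N)$ is $\mathcal I_N$-measurable, and the normalized error is $Z_N+G_N+o_{L^2}(1)$. Let $Y$ be a bounded continuous functional of $W$. Since $\mathbf E[Y\mid\mathcal G_n]\to Y$ in $L^1$, (4.1) gives

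$$
\mathbf E\big[Ye^{\mathrm iu\cdot E}\big]=\lim_N\mathbf E\big[Ye^{\mathrm iu\cdot Z_N-u^\top\Sigma_Nu/2}\big]. \tag{4.3}
$$

Taking $Y=1$ shows that $\liminf_N\mathbf Ee^{-u^\top\Sigma_Nu/2}\to1$ as $u\to0$. Hence $\Sigma_N$ is tight. By Chebyshev's inequality $G_N$ is tight, and therefore so is $Z_N$.

Along a subsequence, $(W,\beta_n,Z_N,\Sigma_N)$ converges in law to some $(W,\beta,Z,\Sigma)$. Skorokhod's representation and (4.2) give $\Sigma\in\mathcal K(\beta)$. Now (4.3) identifies the law of $(W,E)$.

**(3)⇒(2).** Realize $(Z,\Sigma)$ as a function of $W$ and a seed. Approximate it in probability by pairs $(Z^{(n)},\Sigma^{(n)})$ that depend only on the seed and $\mathcal G_n$. Put $M=N-m(\mu+1)n-q$. Applying (3.5) along almost surely convergent subsequences shows that

$$\operatorname{dist}\big(\Sigma^{(n)},\mathcal K_M(H[\beta_n])\big)\to0\quad\text{in probability.}$$

After the coarse measurements, we can therefore choose $P$ of codimension at most $M$ and a matrix $\widehat\Sigma_N$ such that

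$$\widehat\Sigma_N\ge N^{2\nu}\Gamma(PH[\beta_n]P),\qquad \widehat\Sigma_N\to\Sigma\ \text{in probability}.$$

The choice is made measurable by taking the first nearly best pair in a countable dense family.

Measure a basis of $\ker P$, and finish as in Lemma 4.1. This uses at most $N$ measurements, and $\Sigma_N\le\widehat\Sigma_N$. With a fresh standard normal vector $G'$ from the seed, output

$$\widehat F_N=A_N-N^{-\nu}\big(Z^{(n)}+(\widehat\Sigma_N-\Sigma_N)^{1/2}G'\big).$$

Applying (4.1) before conditioning on $G'$ shows that the normalized error converges stably to $Z+\Sigma^{1/2}G$.

The implication (2)⇒(1) is trivial. ∎

Let $e_N$ be the infimum of $\|F-\widehat F_N\|_{L^2}$ over all $N$-measurement methods.

**Theorem 4.3.** *Under Assumptions 1 and 2, $\lim_{N\to\infty}N^{2\nu}e_N^2=\mathbf E\,\mathfrak c(\beta)$.*

*Proof.* Let $M=N+o(N)$. By Proposition 3.4, $\mathfrak c_M(H[\beta_n])\to\mathfrak c(\beta)$ in probability. By (3.2) and (3.3), the convergence also holds in $L^1$.

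For any method, $\mathbf E|Z_N+G_N|^2\ge\mathbf E\operatorname{tr}\Sigma_N$. Together with (4.2), this gives the lower bound.

For the upper bound, take $M=N-m(\mu+1)n-q$. After the coarse measurements, choose $P$ attaining $\mathfrak c_M(H[\beta_n])$ within $1/N$. Measure a basis of $\ker P$, finish as in Lemma 4.1, and output $A_N$. ∎

## 5 First application: formulas for the optimal constant

All functionals in this section are continuous on $L^2$. It therefore suffices to prove each formula for a fixed step function $b$, for which $\mathfrak c(b)=\lim_N\mathfrak c_N(H[b])$.

We use one counting fact. If a decreasing sequence $\lambda_k\ge0$ has $Ax^{-1/\mu}+O(1)$ terms above $x$, then

$$
N^{2\nu}\sum_{k>N}\lambda_k^2\to\frac{A^{2\mu}}{2\nu}. \tag{5.1}
$$

Spectral asymptotics of the kind used below also occur for second variations in optimal control, where they are due to Agrachev [1] and Baranzini [2].

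### 5.1 Exact values

**Theorem 5.1.**

1. *Let $q=1$. Put $\kappa_\pm=\int_0^T\operatorname{tr}\big[(\mathrm i^\mu\beta(t))_\pm^{1/\mu}\big]dt$, where the subscripts denote the positive and negative parts of a Hermitian matrix. Then $\mathcal K(\beta)=[\mathfrak c(\beta),\infty)$ and*
$$\mathfrak c(\beta)=\frac{\kappa_+^{2\mu}+\kappa_-^{2\mu}}{4\nu\,\pi^{2\mu}}.$$

2. *Let $m=2$ and $\mu=1$, with $q$ arbitrary. Then $\mathfrak c(\beta)=\pi^{-2}\big(\int_0^T|\beta_{12}(t)|\,dt\big)^2$.*

*Proof.* (1) List the positive and negative eigenvalues of $H=H[b]$ as $\pm\lambda_k^\pm$, in decreasing order of modulus and padded with zeros. By interlacing,

$$\|PHP\|^2\ge\sum_{k>N}\big((\lambda_k^+)^2+(\lambda_k^-)^2\big)\qquad\text{if }\operatorname{codim}P\le N.$$

Equality can be attained. For each $k\le N$, take the plane of the $k$th positive and $k$th negative eigenvectors, and retain only a line on which the form vanishes. If just one of these eigenvectors exists, delete it.

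The eigenvalues of $b^\top\otimes\mathsf R^\mu$ are those of $\mathrm i^\mu b$, each taken twice. So (5.1) applies to $\lambda_k^\pm$ with $A=2^{-1/\mu}\kappa_\pm/\pi$. Since $\Gamma=2\|PHP\|^2$, the formula follows.

(2) The operators $H_k$ commute. Their nonzero joint eigenvalues form pairs $\pm v_1,\pm v_2,\ldots$ in $\mathbb R^q$. The decreasing sequence $|v_k|$ satisfies (5.1) with $A=(2\pi)^{-1}\int|b_{12}|$. The pairing in (1) attains

$$\sum_k\|PH_kP\|^2=2\sum_{k>N}|v_k|^2.$$

To see that this is minimal, take anticommuting symmetric involutions $\gamma_1,\dots,\gamma_q$ of some size $D$. The operator $\sum\gamma_k\otimes H_k$ has singular values $|v_k|$, each with multiplicity $2D$. Compression by $1\otimes P$ changes it by rank at most $2DN$, and the compression has squared norm $D\sum_k\|PH_kP\|^2$. The Eckart–Young theorem gives the lower bound. Thus $\mathfrak c(b)=4A^2$. ∎

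For $q=1$, Theorem 4.2 now says that every limit error is $\mathfrak c(\beta)^{1/2}G$ plus a conditionally independent term. This is an analogue of Hájek's convolution theorem [12]. The law of $\mathfrak c(\beta)^{1/2}G$ is attained, and by Anderson's inequality it is optimal for every loss that is nondecreasing in the absolute error.

For $m=2$ and $\varphi=\mathrm{id}$, the midpoint rule with $N/2$ steps uses $N$ measurements. By [15, Theorem 3.6], its limit has conditional mean square $\frac T2\int_0^T|\beta_{12}|^2dt$ under our normalization. This is at least $\pi^2/2$ times the optimum.

### 5.2 A dimension-free estimate

Let $\theta_1,\dots,\theta_q$ be independent random signs, and put

$$\Lambda(\beta)=\int_0^T\mathbf E_\theta\operatorname{tr}\Big|\sum_k\theta_k\beta^k(t)\Big|^{1/\mu}dt.$$

We use the noncommutative Khintchine inequality in Schatten norms. For $0<p\le1$, any complex matrices $a_k$ can be written as $y_k+z_k$ with

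$$
\Big\|\Big(\sum y_k^*y_k\Big)^{1/2}\Big\|_p+\Big\|\Big(\sum z_kz_k^*\Big)^{1/2}\Big\|_p
\le L_p\Big(\mathbf E_\theta\Big\|\sum\theta_ka_k\Big\|_p^p\Big)^{1/p}, \tag{5.2}
$$

where $L_p$ depends only on $p$. This is due to Lust-Piquard and Pisier [19] for $p=1$ and to Pisier and Ricard [23] for $p<1$. Haagerup and Musat [11] showed that $L_1=\sqrt3$ is admissible.

**Theorem 5.2.** *There is a constant $C_\mu$ depending only on $\mu$, with $C_1=6$, such that*

$$
\frac1{2\nu}\Big(\frac{\Lambda(\beta)}{2\pi}\Big)^{2\mu}\le\mathfrak c(\beta)\le\frac{C_\mu}{2\nu}\Big(\frac{\Lambda(\beta)}{2\pi}\Big)^{2\mu}.
$$

*In particular, $\mathfrak c(\beta)>0$ whenever $\beta\ne0$.*

*Proof.* For $\Sigma\in\mathcal K(\beta)$, (3.6) gives

$$\operatorname{tr}\Sigma=\mathbf E_\theta\,\theta^\top\Sigma\theta\ge\mathbf E_\theta\,\mathfrak c(\theta\cdot\beta).$$

Theorem 5.1(1) and Jensen's inequality yield the lower bound.

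For the upper bound, put $p=1/\mu$. On each cell apply (5.2) to the real symmetric matrices $a_k=\mathsf m(b^k_c)$, and set $x_k=\frac12\operatorname{Re}(y_k+z_k^*)$. Then $a_k=x_k+x_k^\top$. The $p$-triangle inequality gives

$$\operatorname{tr}\Big(\sum x_k^\top x_k\Big)^{p/2}\le K_p\,\mathbf E_\theta\operatorname{tr}|\theta\cdot a|^p,\qquad K_p=2^{2-3p}L_p^p.$$

Build operators $X_k$ from the $x_k$ as in (3.1), so that $H_k=X_k+X_k^\top$. The eigenvalues of $(\sum X_k^\top X_k)^{1/2}$ satisfy (5.1) with $A\le K_p2^{-p}\Lambda(b)/\pi$. Let $P$ delete the $N$ leading eigenvectors of this operator. Then $\operatorname{tr}\Gamma(PHP)\le8\sum_k\|X_kP\|^2$. This proves the bound with $C_\mu=2(2K_p)^{2\mu}$. For $\mu=1$ the constant is $2L_1^2=6$. ∎

The value $L_1=\sqrt2$ of [6] lowers $C_1$ to $4$.

## 6 Second application: the optimal constant is uncomputable

For skew-symmetric $m\times m$ matrices $A=(A^1,\dots,A^q)$, consider

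$$
dY^i=dW^i,\qquad dZ^k=\tfrac12\sum_{i,j}A^k_{ij}\,Y^i\circ dW^j,\qquad (Y_0,Z_0)=0, \tag{6.1}
$$

with $F=Z_1$. Here $T=1$, $\mu=1$ and $\beta\equiv A$. By Theorem 4.3, $Ne_N^2\to\mathfrak c(A)$. We shall encode the halting problem in $\mathcal K(A)$.

### 6.1 A packing problem

Let $\tau$ be the normalized matrix trace. A *synchronous strategy* for a finite game assigns to each question $x$ finite-dimensional projections $E_{x,a}$ with $\sum_aE_{x,a}=1$. The answers $(a,a')$ to the questions $(x,x')$ then have probability $\tau(E_{x,a}E_{x',a'})$.

We use the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen [14], in the form of [3, Theorem 1.1]:

> From a Turing machine one can compute a finite game with the following property. If the machine halts, some synchronous strategy wins with probability $1$. Otherwise every synchronous strategy wins with probability at most $1/2$.

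The passage from games to graphs in the next lemma follows Mančinska, Roberson and Varvitsiotis [20].

**Lemma 6.1.** *From a Turing machine one can compute a finite graph $(V,\mathcal E)$, possibly with loops, and an integer $k_0$ such that the following hold.*

1. *If the machine halts, there are real projection matrices $(E_v)_{v\in V}$ with $E_vE_{v'}=0$ on all edges and $\sum_v\tau(E_v)=k_0$.*
2. *Suppose that for every $\epsilon>0$ there are matrices $0\le E_v\le1$ with $\tau(E_vE_{v'})\le\epsilon$ on all edges and $\sum_v\tau(E_v)\ge k_0-\epsilon$. Then the machine halts.*

*Proof.* The vertices are the question–answer pairs, and $k_0$ is the number of questions. Join different answers to the same question. Also join every losing pair whose questions are asked with positive probability. A perfect strategy, written over $\mathbb R$, gives (1).

For (2), replace $E_v$ by its spectral projection on $(\epsilon^{1/4},1]$. This lowers its trace by at most $\epsilon^{1/4}$, and it leaves the edge traces at most $\epsilon^{1/2}$.

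Next make the projections belonging to each question orthogonal, one at a time. If $S$ is the sum of those already treated, replace $E$ by the spectral projection of $(1-S)E(1-S)$ on $[1/2,1]$. As $\epsilon\to0$, these changes tend to zero in the normalized Hilbert–Schmidt norm, uniformly in the matrix size.

For each question the traces now sum to at most $1$. Their total tends to $k_0$, so each of these sums tends to $1$. Add the missing projection to one answer of each question. We obtain strategies whose winning probabilities tend to $1$. ∎

### 6.2 The system of Lévy areas

Fix the graph and a rational number $\lambda\in(0,1)$. The *nodes* are the vertices $v$, the edges $e$, and one extra node $o$. A vertex and $o$ each carry one index, and an edge carries two indices $(e,1)$ and $(e,2)$. Let $r$ be the number of indices. Give $\mathbb R^{2r}$ an orthonormal basis consisting of a pair $u_j,u_j'$ for each index $j$.

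Write $u\vee u'=uu'^\top+u'u^\top$. For a node $i$, let $a_i$ be the sum of $u_j\vee u_j'$ over its indices. Put

$$\gamma_\pm=(4/5,\pm3/5)^\top,\qquad \sigma=9/25,\qquad \rho=\gamma_+^\top\gamma_-=7/25.$$

The matrices *of the first kind* are

$$
a_*=\sum_{i\ne o}a_i+\lambda a_o,\qquad a_i\ \text{ for all nodes }i,\qquad
u_{v_\pm}\vee\big(\tfrac45u'_{e,1}\pm\tfrac35u'_{e,2}\big)\ \text{ for }e=\{v_+,v_-\}.
$$

The matrices *of the second kind* are

$$u_v\vee u_o',\qquad u_o\vee u_v',\qquad u_{e,2}\vee u_o'\qquad(v\in V,\ e\in\mathcal E).$$

Each matrix in these lists has the form $a=\begin{pmatrix}0&M\\M^\top&0\end{pmatrix}$. Put $A^a=\begin{pmatrix}0&M\\-M^\top&0\end{pmatrix}$, and let $A$ be the resulting rational tuple.

Let $K\to\infty$ through integers for which $K$ and $\lambda K$ are even. On $\ell^2$ put $D=\operatorname{diag}\big(K/(2\lceil j/2\rceil)\big)_{j\ge1}$, and write $\mathbf a=a\otimes D$. Conjugation by $\operatorname{diag}(1,1\otimes\mathsf R)$ turns $(A^a)^\top\otimes\mathsf R$ into $a\otimes1_2$, up to a sign common to all $a$. Hence the one-cell tuple $H[A]$ is equivalent, up to sign, to $\big((2\pi K)^{-1}\mathbf a\big)_a$.

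Call the frequencies $j\le\lambda K$ the *bulk*, and the frequencies $\lambda K<j\le K$ the *band*. Their projections are $\Pi_{\rm bulk}$ and $\Pi_{\rm band}$. The band has size $\kappa=(1-\lambda)K$.

Let $w$ be the diagonal matrix equal to $\lambda$ on node $o$ and to $1$ elsewhere. Put

$$\Theta=|\mathbf a_*|=w\otimes D,\qquad \Pi_{\rm lo}=\mathbf 1(\Theta\ge1),\qquad \Pi_{\rm hi}=1-\Pi_{\rm lo}.$$

Thus the bulk is low at every node, and the band is low at every node except $o$. The rank of $\Pi_{\rm lo}$ is $2N$, where $N=(r-1+\lambda)K$.

For a projection $P$, define the *excess*

$$\operatorname{ex}(a)=\|P\mathbf aP\|^2-\|\Pi_{\rm hi}\mathbf a\Pi_{\rm hi}\|^2.$$

The limit $\chi(a)=\lim K^{-1}\|\Pi_{\rm hi}\mathbf a\Pi_{\rm hi}\|^2$ equals $2(r-1+\lambda)$ for $a_*$, $2/\lambda$ for $a_o$, and $\|a\|^2$ otherwise. For a covariance matrix $\Sigma$, define $z(a)$ by

$$\Sigma_{aa}=\frac{r-1+\lambda}{2\pi^2}\big(\chi(a)+2(1-\lambda)z(a)\big).$$

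If $\Sigma=N\Gamma(PH[A]P)$, then $z(a)=\operatorname{ex}(a)/(2\kappa)+o(1)$.

Write $z_v^+,z_v^-,z_e$ for the values of $z$ at the three matrices of the second kind, in the order listed. Consider the constraints

$$
\begin{aligned}
z(a)&\le0&&\text{for $a$ of the first kind},\\
z_v^++z_v^-&\le1/\lambda&&\text{for }v\in V,\\
z_e+\sigma(z^-_{v_+}+z^-_{v_-})&\le2\sigma/\lambda&&\text{for }e=\{v_+,v_-\},\\
\textstyle\sum_vz_v^-&\le(|V|-k_0)/\lambda .
\end{aligned} \tag{6.2}
$$

The difficulty is that $P$ may mix all frequencies and all nodes. The next lemma controls this mixing.

**Lemma 6.2.** *Suppose that $\operatorname{codim}P\le N$, that $\|P\mathbf aP\|^2=O(K)$ for all listed $a$, and that $\operatorname{ex}(a_*)\le o(K)$. Then there is a projection $\mathcal P\le\Pi_{\rm lo}$ of rank $N$ such that, for all listed $a$,*

$$
\operatorname{ex}(a)\ge\|\mathcal P\tilde a\mathcal P\|^2+2\|\Pi_{\rm hi}\Theta^{1/2}\tilde a\mathcal P\|^2-o(K),\qquad \tilde a=w^{-1/2}aw^{-1/2}\otimes1. \tag{6.3}
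$$

*Proof.* Shrinking $P$, we may assume that $\operatorname{codim}P=N$. Choose a projection $\Pi$ of rank $2N$ whose range contains $\ker P$ and $\mathbf a_*\ker P$. Then $P=P_0+(1-\Pi)$, where $P_0\le\Pi$ has rank $N$, and

$$\|P\mathbf a_*P\|^2=\operatorname{tr}\big((1-\Pi)\Theta^2\big)+\|P_0\mathbf a_*P_0\|^2.$$

Put $\Delta=\Pi_{\rm lo}-\Pi$, so that $\operatorname{tr}\Delta=0$. The low diagonal blocks of $\Delta^2$ and $\Delta$ agree, and their high diagonal blocks are opposite. Hence

$$\operatorname{ex}(a_*)\ge\operatorname{tr}\big(\Delta(\Theta^2-1)\big)=\operatorname{tr}\big(\Delta^2|\Theta^2-1|\big).$$

For a small fixed $\epsilon$, only $O(\epsilon K)$ eigenvalues of $\Theta^2$ lie within $\epsilon$ of $1$. On the remaining spectral subspace, $(1+\Theta)^2\le C_\epsilon|\Theta^2-1|$. Letting $K\to\infty$ and then $\epsilon\to0$ gives $\|(1+\Theta)\Delta\|=o(\sqrt K)$. Consequently

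$$\|\mathbf a\Delta\|=o(\sqrt K),\qquad \|\Pi_{\rm hi}P_0\|\le\|\Pi_{\rm hi}\Delta\|=o(\sqrt K).$$

Let $\iota$ be an isometry of $\mathbb R^N$ onto $\operatorname{ran}P_0$. Then

$$\|P\mathbf aP\|^2=\|\iota^\top\mathbf a\iota\|^2+2\|(1-\Pi)\mathbf a\iota\|^2+\|(1-\Pi)\mathbf a(1-\Pi)\|^2.$$

Replace $1-\Pi$ by $\Pi_{\rm hi}$, and then replace $\iota$ by $\Pi_{\rm lo}\iota$. Since $\|\mathbf a\Pi_{\rm hi}\|_{\rm op}$ is bounded, each norm changes by $o(\sqrt K)$. With $Y=\Theta^{1/2}\Pi_{\rm lo}\iota$, we obtain

$$\operatorname{ex}(a)=\|Y^\top\tilde aY\|^2+2\|\Pi_{\rm hi}\Theta^{1/2}\tilde aY\|^2+o(K).$$

Write $Y=O|Y|$, where $O$ is an isometry into the low space. We have $Y^\top Y\ge1-\iota^\top\Pi_{\rm hi}\iota$, and the subtracted matrix has trace $o(K)$. Thus the contraction $C_0=\max(|Y|,1)^{-1}$ satisfies $\|YC_0-O\|=o(\sqrt K)$.

Replacing $Y$ by $YC_0$ can only decrease the two norms. The operators $\tilde a$ and $\Pi_{\rm hi}\Theta^{1/2}\tilde a$ are bounded uniformly in $K$, so we may then replace $YC_0$ by $O$. This proves (6.3) with $\mathcal P=OO^\top$. ∎

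**Lemma 6.3.** *The machine halts if and only if, for every rational $\lambda\in(0,1)$, some $\Sigma\in\mathcal K(A)$ satisfies (6.2).*

*Proof.* **Suppose that the machine halts.** Take the projections of Lemma 6.1(1). For each edge, the matrix

$$E_e=\gamma_+\gamma_+^\top\otimes E_{v_+}+\gamma_-\gamma_-^\top\otimes E_{v_-}$$

is a projection, since $E_{v_+}E_{v_-}=0$.

Let $\kappa$ be a multiple of the matrix size, and repeat these projections on consecutive blocks of band frequencies. Their commutators with $D$ then have operator norm $O(1/K)$. Define $P$ as follows.

- In the bulk, delete all unprimed coordinates and retain all primed ones.
- In the band, at a node $i\ne o$, let $P$ be $E_i$ on the unprimed coordinates and $1-E_i$ on the primed ones.
- Everywhere else, let $P$ be the identity.

Then $\operatorname{codim}P=N$, and the bulk contributes nothing to any form. The matrices of the first kind have excess $o(K)$, because $E_i(1-E_i)=0$ and $(1-E_e)(\gamma_\pm\otimes E_{v_\pm})=0$.

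Since $\int_\lambda^1t^{-2}dt=(1-\lambda)/\lambda$, the other limits are

$$z_v^+=\frac{\tau(E_v)}\lambda,\qquad z_v^-=\frac{1-\tau(E_v)}\lambda,\qquad z_e=\frac{\sigma\,(\tau(E_{v_+})+\tau(E_{v_-}))}\lambda.$$

Any limit point of $N\Gamma(PH[A]P)$ therefore lies in $\mathcal K(A)$ and satisfies (6.2).

**Conversely, suppose that $\Sigma\in\mathcal K(A)$ satisfies (6.2).** By (3.5), there are projections $P$ of codimension at most $N$ with

$$\operatorname{ex}(a)\le2\kappa z(a)+o(K)\quad\text{for all listed }a.$$

Take $\mathcal P$ from Lemma 6.2. We write $\approx$ for equality up to $o(\sqrt K)$ in Hilbert–Schmidt norm. By (6.3), $\mathcal P\tilde a\mathcal P\approx0$ for every $a$ of the first kind.

*Step 1: decomposition by nodes.* The involution $S=\tilde a_*$ exchanges primed and unprimed coordinates. Since $\mathcal P$ has half the rank of $\Pi_{\rm lo}$,

$$\|S\mathcal PS-(\Pi_{\rm lo}-\mathcal P)\|^2=2\|\mathcal PS\mathcal P\|^2=o(K).$$

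Let $\pi_i$ project onto node $i$. Then $\tilde a_i$ is a positive multiple of $S\pi_i$. Hence $(\Pi_{\rm lo}-\mathcal P)\pi_i\mathcal P\approx S\mathcal PS\pi_i\mathcal P\approx0$, and $\mathcal P\approx\sum_i\pi_i\mathcal P\pi_i$.

Let $X_i$ be the unprimed diagonal block of $\pi_i\mathcal P\pi_i$. It is a positive contraction on the low frequencies of node $i$, and the corresponding primed block is $\approx1-X_i$.

If $u$ and $u'$ belong to different nodes, the blocks of $\mathcal P$, viewed as operators on $\ell^2$, therefore satisfy

$$
\big\|\mathcal P\big((u\vee u')\otimes1\big)\mathcal P\big\|^2=2\operatorname{tr}(\mathcal P_{uu}\mathcal P_{u'u'})+o(K). \tag{6.4}
$$

*Step 2: invariance of the band.* Put $\tau_b(Y)=\kappa^{-1}\operatorname{tr}(\Pi_{\rm band}Y)$ and $\delta=1/\lambda-1$. The band is high at $o$, and $D\ge1$ on it. Applying (6.3) and (6.4) to the matrices of the second kind gives

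$$
\begin{aligned}
z_v^++o(1)&\ge\tau_b(X_v)+\kappa^{-1}\operatorname{tr}\big(X_v(\Pi_{\rm bulk}-X_o)\big),\\
z_v^-+o(1)&\ge1-\tau_b(X_v)+\kappa^{-1}\operatorname{tr}\big(X_o(1-X_v)\big),\\
z_e+o(1)&\ge\tau_b\big((X_e)_{22}\big).
\end{aligned} \tag{6.5}
$$

The $\tau_b$ terms come from the second norm in (6.3). The other traces come from the first norm, and they are nonnegative.

Let $\check X_v$ be the compression of $X_v$ to the bulk. The two bulk traces in (6.5) add up to

$$\operatorname{tr}(\check X_v-\check X_v^2)+\operatorname{tr}(X_o-X_o^2)+\|\check X_v-X_o\|^2.$$

Since $X_v^2\le X_v$, this is at least $\|\Pi_{\rm band}X_v\Pi_{\rm bulk}\|^2$. The second constraint in (6.2) yields

$$
\kappa^{-1}\|\Pi_{\rm band}X_v\Pi_{\rm bulk}\|^2\le\delta+o(1). \tag{6.6}
$$

*Step 3: orthogonality on edges.* Fix $e=\{v_+,v_-\}$ and write $X_\pm=X_{v_\pm}$. For the two matrices of the first kind joining $v_\pm$ to $e$, (6.4) gives

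$$\operatorname{tr}\big((\gamma_\pm\gamma_\pm^\top\otimes X_\pm)(1-X_e)\big)=o(K).$$

Both factors are positive contractions, so their product is $\approx0$. Thus $X_eT_e\approx T_e$, where $T_e=\sum_\pm\gamma_\pm\gamma_\pm^\top\otimes X_\pm$. Direct multiplication shows that

$$(T_e)_{22}=\sigma(X_++X_-),\qquad (T_e^2)_{22}=\sigma(X_+^2+X_-^2)-\sigma\rho(X_+X_-+X_-X_+).$$

Expand the inequality $\tau_b\big(((X_e-T_e)^2)_{22}\big)\ge0$, and use $X_e^2\le X_e$ and $X_\pm^2\le X_\pm$. We find

$$\tau_b\big((X_e)_{22}\big)\ge\sigma\tau_b(X_++X_-)+2\sigma\rho\,\tau_b(X_+X_-)-o(1).$$

Together with (6.5) and the third constraint, this gives $\tau_b(X_+X_-)\le\delta/\rho+o(1)$.

*Step 4: the packing.* Let $E_v$ be the compression of $X_v$ to the band. By Step 3, (6.6) and the Cauchy–Schwarz inequality,

$$\tau(E_{v_+}E_{v_-})\le\delta/\rho+\delta+o(1).$$

By (6.5) and the last constraint,

$$\sum_v\tau(E_v)\ge k_0-|V|\delta-o(1).$$

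Let $K\to\infty$ and then $\lambda\uparrow1$. Lemma 6.1(2) shows that the machine halts. ∎

### 6.3 The uncomputability theorem

**Theorem 6.4.** *Consider pairs $(A,t)$, where $A$ is a tuple of rational skew-symmetric matrices and $t$ is rational. The set of pairs for which the system (6.1) satisfies*

$$\lim_{N\to\infty}Ne_N^2>t$$

*is not recursively enumerable. In particular, no algorithm computes this limit to a prescribed accuracy from $A$.*

*Proof.* The constraints (6.2) can be written as $\ell_j(\Sigma)\le s_j$. Each $\ell_j$ is a nonnegative rational combination of diagonal entries, and each $s_j$ is a computable rational multiple of $\pi^{-2}$. Every diagonal entry occurs in some $\ell_j$. Hence the set

$$\mathcal C=\{y:\ y_j\ge\ell_j(\Sigma)\text{ for all }j,\text{ for some }\Sigma\in\mathcal K(A)\}$$

is closed. It is convex by Proposition 3.4, it lies in the nonnegative orthant, and it is closed under increasing coordinates.

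If (6.2) has no solution in $\mathcal K(A)$, the separation theorem gives $\alpha\ge0$ with $\inf_{y\in\mathcal C}\alpha\cdot y>\alpha\cdot s$. After a small increase, we may take all $\alpha_j$ positive and rational.

Write $\sum_j\alpha_j\ell_j(\Sigma)=\sum_a\omega_a\Sigma_{aa}$, and choose positive rationals $t_a$ with $t_a^2\le\omega_a$ sufficiently close to $\omega_a$. By (3.6),

$$
\mathfrak c\big((t_aA^a)_a\big)=\min_{\Sigma\in\mathcal K(A)}\sum_at_a^2\Sigma_{aa}>t>\alpha\cdot s \tag{6.7}
$$

for some rational $t$. Conversely, any such data $(\alpha,(t_a),t)$ certify that (6.2) has no solution in $\mathcal K(A)$.

Suppose that the set in the theorem were recursively enumerable. Given a Turing machine, we could search over all rational $\lambda,\alpha,(t_a),t$ for a certificate (6.7). By Lemma 6.3, this search terminates exactly when the machine does not halt. The non-halting machines would then be recursively enumerable, which is false. ∎

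## 7 Conclusion

For methods that use $N$ adaptive Wiener integrals, the possible stable limits of the normalized error are described completely by the convex set $\mathcal K(\beta)$. This set gives the exact minimal root-mean-square error. The constant has a closed form for scalar outputs and for two non-commuting noises, and it is known in general up to a dimension-free factor. Its exact value for general systems is uncomputable.

These results concern the number of measurements, and we make no claim about the arithmetic cost of the optimal methods. In Theorem 6.4 the dimensions $m$ and $q$ are part of the input. We do not know whether uncomputability persists for fixed dimensions or for scalar noise.
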